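\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{result}[thm]{Result}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\length}{length}

\title{The Dirichlet and Robin spectra of convex polytopes: spectral finiteness in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inverse spectral problem for the Laplacian on convex polytopes in $\R^d$, $d\ge2$. We prove that almost every convex polytope with $N$ facets is isospectral to only finitely many non-congruent convex polytopes with at most $N$ facets. This holds for the Dirichlet condition and for every Robin condition with non-zero parameter. In the Dirichlet case, finitely many eigenvalues already give the same conclusion. The proof uses the first exponentially small term of the heat trace, together with analytic continuation in the space of polytopes.
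\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and let $\beta\in\R\cup\{\infty\}$. We consider the eigenvalue problem
\[
-\Delta u=\lambda u\ \text{ in }\Omega,\qquad \frac{\pa u}{\pa n}+\beta u=0\ \text{ on }\pa\Omega .
\]
Here $\beta=\infty$ stands for the Dirichlet condition, $\beta=0$ is the Neumann condition, and the remaining values are Robin conditions. The eigenvalues form a sequence $\lambda_1<\lambda_2\le\cdots\to\infty$. For fixed $\beta$, two domains are \emph{isospectral} if their sequences agree. By Weyl's law, isospectral domains have the same volume.

Kac \cite{Kac} asked whether isospectral domains must be congruent. Gordon, Webb and Wolpert \cite{GWW} gave a counterexample consisting of non-convex polygons. In dimensions $d\ge4$ there are convex counterexamples \cite{Ur,GW}. For convex polygons the question remains open; see \cite[\S1.2]{Ell} for a recent account. The positive results for polygons concern small families. The Dirichlet spectrum distinguishes triangles from one another \cite{Du,GM}, and likewise parallelograms \cite{LR} and non-obtuse trapezoids \cite{HLR}. For a triangle, finitely many eigenvalues suffice \cite{CD}. The Robin spectrum distinguishes rectangles \cite{La}.

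Less is known about polytopes in dimension three and higher. The small-time expansion of the Dirichlet heat trace of a polytope has only $d+1$ terms (see \cite{Fe}), which is too few even for tetrahedra. The diffractive wave trace formulas of \cite{Hi,FW,FHH} apply to isolated cone points and do not cover the edges and vertices of a polyhedron. To our knowledge, it has not been known whether a generic convex polyhedron, or even a generic tetrahedron, can be deformed isospectrally.

Our starting point is the work of Dryden, Gordon, Moreno, Rowlett and Villegas-Blas \cite{DGMRV}, who proved generic spectral finiteness for the \emph{Steklov} problem on convex polygons. Their method has three parts. Eigenvalue bounds, obtained from test functions supported in long thin regions, prevent an isospectral family from degenerating. An asymptotic invariant reveals lengths once a genericity condition excludes cancellation. Lemmas from Euclidean geometry then recover the shape. We carry out this program for the Laplacian in every dimension.

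\begin{result}\label{res:1}{\rm [See Theorem~\ref{thm:finite}.]}
Let $d\ge2$ and $N\ge d+1$, and impose the Dirichlet condition or a Robin condition with $\beta\neq0$. Outside a closed set of measure zero, a convex polytope in $\R^d$ with $N$ facets is isospectral to only finitely many non-congruent convex polytopes with at most $N$ facets. All of them have exactly $N$ facets.
\end{result}

\begin{result}{\rm [See Theorem~\ref{thm:fewer}.]}
In the Dirichlet case, each such polytope is determined up to the same finitely many possibilities by a finite initial segment of its spectrum.
\end{result}

In particular, almost every simplex is determined among simplices up to finitely many possibilities. For $d=2$, Result~\ref{res:1} answers the convex Dirichlet case of a question recorded in \cite[\S6]{DGMRV}. We do not prove uniqueness, we give no bound on the size of the finite set, and our argument does not cover the Neumann condition.

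The invariant of \cite{DGMRV} is the characteristic polynomial of Levitin, Parnovski, Polterovich and Sher, which displays many lengths at once. Our substitute is the decay rate of the remainder in the heat trace, which displays only one. We show that when an edge of the polytope is about to collapse, this rate is the length of a short closed path near that edge, and no cancellation occurs. Different edges and different paths are heard in different regions of the space of polytopes. However, the statement that a length is locally a function of the spectrum is an analytic identity, so it spreads from one region to a whole connected family. In this way we collect enough lengths to make the polytope rigid.

Several ingredients have earlier sources. The Brownian representation of the heat trace goes back to Kac \cite{Kac}, and Goldman \cite{Go} related it to the convex hull of the Brownian bridge. The link between exponentially small terms and closed geodesics is classical \cite{SW}. The extremal problem in \S\ref{ss:paths} is related to the description of shortest billiard trajectories in \cite{BB}. Analytic dependence on the shape was used to prove generic spectral statements by Wolpert \cite{Wo} and, for polygons, by Hillairet and Judge \cite{HJ}.

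\subsection{Organization of this work}
Section~\ref{s:prelim} sets up the space of polytopes and collects facts about the heat trace. Section~\ref{s:bounds} contains the eigenvalue bounds and the resulting compactness. In Section~\ref{s:hear} we identify the lengths that can be heard near a collapsing edge. The finiteness theorems are proved in Section~\ref{s:finite}, and Section~\ref{s:outlook} lists what remains open.

\section{Preliminaries}\label{s:prelim}

\subsection{Convex polytopes}

\begin{nota}
For $\nu\in(S^{d-1})^N$ and $h\in\R^N$, put
\[
P(\nu,h)=\{x\in\R^d:\ \nu_i\cdot x<h_i,\ i=1,\dots,N\},
\]
and let $V(\nu,h)$ be its volume. Let $\cP_N$ be the set of pairs $(\nu,h)$ for which $P(\nu,h)$ is a non-empty bounded polytope with $N$ facets. It is an open subset of $(S^{d-1}\times\R)^N$, and ``measure zero'' refers to this manifold. We identify a pair with its labeled polytope. The orbits of the group of rigid motions have dimension $d(d+1)/2$, and we write
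\[
D=dN-d(d+1)/2
\]
for their codimension.
\end{nota}

\begin{defn}
A polytope in $\cP_N$ is \emph{admissible} if it is simple and any $d$ of its normals $\nu_i$ are linearly independent. A \emph{chamber} is a connected component of the set of admissible polytopes.
\end{defn}

The admissible polytopes form an open set whose complement is semialgebraic of positive codimension. The labeled face lattice is constant on each chamber. Each chamber is invariant under the connected group $GL^+(d,\R)$.

Let $P(\nu,h)$ be admissible and let $I$ be a set of $d+1$ indices. There is a linear relation $\sum_{i\in I}c_i\nu_i=0$. It is unique up to scale, and all $c_i\ne0$. Put
\[
\ell_I(h)=\sum_{i\in I}c_ih_i=\sum_{i\in I}c_i(h_i-\nu_i\cdot x)\qquad(x\in\R^d).
\]
Then $\ell_I(h)=0$ exactly when the $d+1$ hyperplanes have a common point. Distinct sets $I$ give non-proportional linear forms $\ell_I$.

\begin{defn}\label{def:circuit}
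The \emph{circuit} of an edge is the set $I$ indexing the $d-1$ facets that contain the edge and the two facets at its ends. For a circuit we normalize $c$ so that $|c|=1$ and $\ell_I(h)>0$, and we set
\[
I_\pm=\{i\in I:\pm c_i>0\},\qquad \kappa_i=\frac{c_i}{\ell_I(h)},\qquad w_i=\kappa_i\nu_i .
\]
\end{defn}

Evaluate $\ell_I(h)$ at the two endpoints of the edge. This shows that both end facets belong to $I_+$, and that for fixed $\nu$ the edge length is a positive multiple of $\ell_I(h)$. Thus
\begin{equation}\label{eq:rel}
|I_+|\ge2,\qquad \sum_{i\in I}\kappa_i\nu_i=0,\qquad \sum_{i\in I}\kappa_ih_i=1 .
\end{equation}
The vectors $-w_i$ are the gradients of the barycentric coordinates of the simplex bounded by the $d+1$ hyperplanes. So the tuple $w=(w_i)_{i\in I}$ is real analytic on the chamber, and a linear map $A$ replaces each $w_i$ by $A^{-T}w_i$.

Now fix $\nu$ and consider the \emph{type cone}
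\[
\cT=\{h'\in\R^N:\ \ell_I(h')>0\text{ for every circuit }I\text{ of }P(\nu,h)\}.
\]
It consists of those $h'$ for which $P(\nu,h')$ has the same normal fan as $P(\nu,h)$; see \cite{McM}. All these polytopes therefore lie in the same chamber. We call a circuit $I$ a \emph{wall circuit} of $P(\nu,h)$ if $\ell_I$ vanishes on a codimension-one face of $\overline{\cT}$. Invertible linear maps preserve wall circuits.

The next lemma is the geometric fact on which our results rest.

\begin{lemma}\label{lem:rigid}
Let $(\dot\nu,\dot h)$ be a tangent vector at an admissible polytope. Suppose that for every wall circuit, all inner products $w_i\cdot w_j$ have derivative zero along $(\dot\nu,\dot h)$. Then $(\dot\nu,\dot h)$ is an infinitesimal rigid motion.
\end{lemma}

\begin{proof}
For fixed $\nu$, each vertex is a linear function of $h$. The forms $\ell_I$ of all circuits vanish at $h$ if and only if these vertices coincide, that is, if and only if $h_i=a\cdot\nu_i$ for some $a\in\R^d$. This common kernel is the largest linear subspace of $\overline\cT$, so it is also the common kernel of the forms of the wall circuits. Hence the vectors $(\kappa_i)$ of the wall circuits, extended by zero, span the space of all linear relations among $\nu_1,\dots,\nu_N$.

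For a wall circuit, $|\kappa_i|=|w_i|$ is stationary, so $\dot\kappa_i=0$. Differentiating \eqref{eq:rel} gives $\sum\kappa_i\dot\nu_i=0$ and $\sum\kappa_i\dot h_i=0$. Thus every linear relation among the $\nu_i$ also holds among the $\dot\nu_i$ and among the $\dot h_i$. It follows that $\dot\nu_i=A\nu_i$ and $\dot h_i=a\cdot\nu_i$ for some linear map $A$ and some vector $a$. The products $\nu_i\cdot\nu_j$ are stationary for $i,j$ in a wall circuit, and these normals span $\R^d$. So $A$ is skew-symmetric.
\end{proof}

\subsection{The heat trace}
For $t>0$ write $Z_\beta(t;P)=\sum_je^{-t\lambda_j}$. Two polytopes are isospectral if and only if their heat traces agree for all $t$.

\begin{lemma}\label{lem:analytic}
Let $P_s$ be a real analytic family of convex polytopes with constant labeled face lattice, and fix $t>0$.
\begin{enumerate}[(a)]
\item $Z_\infty(t;P_s)$ is analytic in $s$, and $Z_\beta(t;P_s)$ is jointly analytic in $s$ and $\beta\in\R$.
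\item As $\beta\to+\infty$, the differential of $Z_\beta(t;P_s)$ in $s$ converges to that of $Z_\infty(t;P_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s_0$ and write $P=P_{s_0}$. Barycentric subdivision gives piecewise affine homeomorphisms $P\to P_s$ that are analytic in $s$. The Robin form and the squared $L^2$ norm pull back to
\[
a_s(u)=\int_P A_s\nabla u\cdot\nabla\bar u+\beta\int_{\pa P}k_s|u|^2,\qquad m_s(u)=\int_PJ_s|u|^2 .
\]
For $\beta=\infty$ we restrict to $H^1_0$ and omit the boundary term. The coefficients are piecewise constant and analytic in $s$, and they equal the identity or $1$ at $s_0$.

Let $\Gamma=\{-R+\rho e^{\pm i\pi/4}:\rho\ge0\}$. For $z\in\Gamma$ and $s$ in a small complex neighborhood of $s_0$, we have
\[
|a_s(u)-z\,m_s(u)|\ge c\|u\|_{H^1}^2 .
\]
The constants $R,c>0$ and the neighborhood can be chosen uniformly for $\beta\in[0,\infty]$, since both terms of $a_{s_0}$ are then non-negative. By the trace inequality they can also be chosen uniformly for $\beta$ in a bounded subset of $\mathbb C$.

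By the Lax--Milgram theorem, the resolvent $(z-H_s)^{-1}$ of the associated operator is holomorphic in the parameters and uniformly bounded from $L^2$ to $H^1$. The embedding $H^1\subset L^2$ belongs to the Schatten class of order $d+1$, so $(z-H_s)^{-d-1}$ is uniformly bounded in trace norm. After $d$ integrations by parts in the Cauchy integral for the semigroup, $Z_\beta$ becomes a constant multiple of
\[
t^{-d}\int_\Gamma e^{-tz}\operatorname{Tr}(z-H_s)^{-d-1}\,dz .
\]
This proves (a). It also shows that the functions $Z_\beta$, $\beta\ge0$, are uniformly bounded on a fixed complex neighborhood of $s_0$. For real $s$, the Robin eigenvalues increase to the Dirichlet eigenvalues as $\beta\to+\infty$, so $Z_\beta\to Z_\infty$. Vitali's theorem gives (b).
\end{proof}

Let $B$ be the Brownian bridge in $\R^d$ from $0$ to $0$ in time $1$, for the generator $\Delta$, and put $M_i=\max_\tau\nu_i\cdot B(\tau)$. The Dirichlet heat kernel at $(x,x)$ equals $(4\pi t)^{-d/2}$ times the probability that the loop $x+\sqrt t\,B$ stays in the domain. This loop stays in $P(\nu,h)$ exactly when $x\in P(\nu,h-\sqrt t\,M)$. Integrating over $x$ gives
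\begin{equation}\label{eq:kac}
(4\pi t)^{d/2}Z_\infty\big(t;P(\nu,h)\big)=\E\,V(\nu,h-\sqrt t\,M).
\end{equation}

We also use Schilder's theorem \cite[\S5.2]{DZ} in its form for the bridge. As $t\to0$, the loops $\sqrt t\,B$ satisfy a large deviation principle in the uniform topology, with speed $1/t$ and rate $\frac14\int_0^1|\gamma'|^2$. Let $Y$ be a functional on loops that is Lipschitz for the uniform norm, positively homogeneous of degree one, and invariant under translation and reparametrization. Suppose that $\sigma=\sup_\gamma Y(\gamma)/\length(\gamma)$ is positive. The infimum of the rate over $\{Y>y\}$, and also over $\{Y\ge y\}$, is $y^2/(4\sigma^2)$ for $y>0$. Consequently
\begin{equation}\label{eq:ldp}
\lim_{t\to0}\,t\log\E\big(\sqrt t\,Y(B)-1\big)_+^d=-\frac1{4\sigma^2}.
\end{equation}
Indeed, the lower bound follows by restricting to $\{\sqrt t\,Y>1+\varepsilon\}$. The upper bound follows from H\"older's inequality, because $Y(B)$ has moments of all orders.

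\section{Eigenvalue bounds and compactness of isospectral sets}\label{s:bounds}

We begin with a Dirichlet counterpart of the thin passage estimates of \cite[\S3]{DGMRV}. A long convex body has room for two disjoint test functions of nearly minimal energy.

\begin{prop}\label{prop:long}
Let $\Omega\subset\R^d$ be a bounded convex domain with Dirichlet eigenvalues $\lambda_1,\lambda_2$. If $\delta:=\sqrt{\lambda_1}\diam\Omega>8$, then
\[
\frac{\lambda_2}{\lambda_1}\le\frac{1+d^2\pi^2\delta^{-2/3}}{(1-4\delta^{-2/3})^2}.
\]
\end{prop}

\begin{proof}
Scale so that $\lambda_1=1$, and put $R=\delta^{1/3}$. We first localize by the averaging argument of Lieb \cite{Li}. Let $u$ and $\varphi$ be the normalized first eigenfunctions of $\Omega$ and of a cube of diameter $R$, extended by zero. The functions $u_y=u\,\varphi(\cdot-y)$ satisfy
\[
\int\|u_y\|^2\,dy=1,\qquad\int\|\nabla u_y\|^2\,dy=1+d^2\pi^2R^{-2}.
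\]
So there is a subdomain $\Omega'\subset\Omega$ of diameter at most $R$ with $\lambda_1(\Omega')\le1+d^2\pi^2R^{-2}$.

Choose $x\in\Omega'$ and $b\in\overline\Omega$ with $|b-x|\ge\delta/2$, and put $\theta=4R/\delta<1$. By convexity, $\Omega''=(1-\theta)\Omega'+\theta b$ lies in $\Omega$. Its points have distance greater than $\theta\delta/2-R=R$ from $x$, so it is disjoint from $\Omega'$. The min-max principle gives $\lambda_2\le\lambda_1(\Omega'')=(1-\theta)^{-2}\lambda_1(\Omega')$.
\end{proof}

\begin{prop}\label{prop:compact}
Fix $\beta\ne0$, and let $Q_n$ be convex polytopes with at most $N$ facets. Assume one of the following:
\begin{enumerate}[(i)]
\item the volumes and the numbers $|\lambda_1(Q_n)|$ are bounded;
\item $\beta=\infty$, and $\lambda_1(Q_n)$ and $\lambda_2(Q_n)$ do not depend on $n$.
\end{enumerate}
Then, after translations, a subsequence converges in the Hausdorff metric to a convex polytope $Q$ with non-empty interior and at most $N$ facets. Along this subsequence $\lambda_j(Q_n)\to\lambda_j(Q)$ for all $j$. If $Q$ has exactly $N$ facets, then after relabeling the convergence holds in $\cP_N$.
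\end{prop}

\begin{proof}
We first bound the inradius $r_n$ from below. Suppose that $\beta\in(0,\infty]$ and that $Q_n$ lies in a slab of width $a$. Integrating along chords perpendicular to the slab shows that $\lambda_1(Q_n)$ is at least the first eigenvalue of an interval of length $a$ with the same boundary condition. That eigenvalue tends to infinity as $a\to0$. So the widths are bounded below, and by John's theorem so are the $r_n$. If $\beta<0$, the constant test function and the inequality $|Q_n|\le r_n|\pa Q_n|$ for convex bodies give
\[
\lambda_1(Q_n)\le\beta\,|\pa Q_n|/|Q_n|\le\beta/r_n ,
\]
and again $r_n$ is bounded below.

The diameters are bounded. In case (i) this follows from $|Q_n|\ge c_d\,r_n^{d-1}\diam Q_n$. In case (ii) it follows from Proposition~\ref{prop:long}, since $\lambda_2>\lambda_1$. We may therefore assume that all $Q_n$ contain a fixed ball about $0$ and lie in another. Describe each $Q_n$ by $N$ half-spaces, repeating some if necessary, and pass to a subsequence along which these converge. This gives $Q$ and the last assertion.

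Finally, the radial maps $Q\to Q_n$ are uniformly bi-Lipschitz. The gradients of the gauge functions converge almost everywhere, and hence so do the coefficients of the pulled-back forms, both in $Q$ and on $\pa Q$. The eigenvalues then converge, by the min-max principle and the compactness of the maps from $H^1(Q)$ to $L^2(Q)$ and $L^2(\pa Q)$.
\end{proof}

\section{Lengths that can be heard near a wall}\label{s:hear}

Throughout this section $\beta=\infty$.

\subsection{The first exponentially small term}
We first describe how the volume changes when an edge collapses.

\begin{lemma}\label{lem:wall}
Let $I$ be a wall circuit of an admissible polytope with normals $\nu^*$ and type cone $\cT$. There are a point $h^*\in\pa\cT$ with $\ell_I(h^*)=0$ and a neighborhood of $(\nu^*,h^*)$ on which
\[
V(\nu,h)=p_\nu(h)+b_\nu\,\ell_I(h)_+^d ,
\]
where $p_\nu$ is a polynomial in $h$ and $b_\nu\neq0$.
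\end{lemma}

\begin{proof}
Choose $h^*$ in the face of $\overline\cT$ on which $\ell_I$ vanishes, in such a way that $\ell_{I'}(h^*)\ne0$ for every other set $I'$ of $d+1$ indices. Write $f_i(x)=h_i-\nu_i\cdot x$. At $(\nu^*,h^*)$ the hyperplanes indexed by $I$ meet at a point $x^*$. This point is the limit of a collapsing edge, so $f_i(x^*)\ge0$ for all $i$. By the choice of $h^*$, the inequality is strict for $i\notin I$.

Fix a large open simplex $\Sigma$ that contains $x^*$ and all the nearby polytopes, with facets in general position relative to the $N$ hyperplanes. Put $Q=\{x\in\Sigma:f_i>0\text{ for }i\notin I\}$. Inclusion--exclusion gives
\[
V(\nu,h)=\sum_{T\subset I_-}(-1)^{|T|}\,\big|\{x\in Q:\ f_i>0\ (i\in I_+),\ f_j<0\ (j\in T)\}\big| .
\]
If $T\ne I_-$, at least one hyperplane of $I$ is missing, and the hyperplanes that occur are in general position. The corresponding set is then either empty for all nearby parameters, or a simple polytope of constant combinatorial type. In both cases its volume is a polynomial in $h$.

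If $T=I_-$, the conditions read $c_if_i>0$ for all $i\in I$. Since $\sum c_if_i=\ell_I(h)$, they define the empty set when $\ell_I(h)\le0$. Otherwise they define a small simplex near $x^*$, which lies in $Q$. Its volume is a positive multiple of $\ell_I(h)^d$.
\end{proof}

Let $w=(w_i)_{i\in I}$ be any tuple of vectors with sum zero. For a closed curve $\gamma$, define
\[
Y_w(\gamma)=\sum_{i\in I_+}\max_{x\in\gamma}w_i\cdot x+\sum_{j\in I_-}\min_{x\in\gamma}w_j\cdot x,
\qquad \sigma(w)=\sup_\gamma\frac{Y_w(\gamma)}{\length(\gamma)} .
\]
The functional $Y_w$ is translation invariant. The function $\sigma$ is continuous, positively homogeneous of degree one, and invariant under $O(d)$. For the tuple in Definition~\ref{def:circuit} we have
\begin{equation}\label{eq:Y}
Y_w(B)=\ell_I(M)/\ell_I(h).
\end{equation}
Geometrically, $1/\sigma(w)$ is the length of the shortest loop for which the edge collapses when each facet is pushed inward by the extent of the loop in the normal direction.

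\begin{prop}\label{prop:hear}
Let $I$ be a wall circuit of some polytope in a chamber $\cC$. Let $\cO$ be a non-empty open set of tuples with sum zero, invariant under $O(d)$ and under positive scalings, on which $\sigma>0$. Then there is a non-empty open set $\cV\subset\cC$ such that $w\in\cO$ throughout $\cV$, and any two isospectral polytopes in $\cV$ have the same value of $\sigma(w)$.
\end{prop}

\begin{proof}
Any two tuples that have sum zero and span $\R^d$ differ by a linear map. Since $\cO$ is open and invariant under reflections, we may apply an element of $GL^+(d,\R)$ and assume that the given polytope has $w\in\cO$. Let $\nu^*$ be its normals, and take $h^*$ from Lemma~\ref{lem:wall}. There are a number $\rho>0$ and a neighborhood $\mathcal N$ of $(\nu^*,h^*)$ such that the formula of that lemma holds at $(\nu,h-\sqrt t\,M)$ whenever $(\nu,h)\in\mathcal N$ and $\sqrt t\,|M|<\rho$.

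Let $P=P(\nu,h)\in\mathcal N\cap\cC$. We insert this formula in \eqref{eq:kac}, and use \eqref{eq:Y} together with the identity
\[
(1-y)_+^d=(1-y)^d-(-1)^d(y-1)_+^d .
\]
On the event $\sqrt t\,|M|\ge\rho$, all terms are bounded by a polynomial in $|M|$ for $t\le 1$, and $|M|$ has Gaussian tails. We obtain
\begin{equation}\label{eq:expansion}
(4\pi t)^{d/2}Z_\infty(t;P)=q_P(\sqrt t)+b_P\,\E\big(\sqrt t\,Y_w(B)-1\big)_+^d+O(e^{-c_0/t})\qquad(t\to0).
\end{equation}
Here $q_P$ is a polynomial, $b_P\ne0$, and $c_0>0$ does not depend on $P$.

Let $\cV$ be the set of $P\in\mathcal N\cap\cC$ with $w\in\cO$ and $1/(4\sigma(w)^2)<c_0$. This set is open. It is non-empty, because letting $h\to h^*$ within $\cT$ multiplies $w$ by a positive factor that tends to infinity. For $P\in\cV$, \eqref{eq:ldp} and \eqref{eq:expansion} give
\[
\lim_{t\to0}\,t\log\big|(4\pi t)^{d/2}Z_\infty(t;P)-q_P(\sqrt t)\big|=-\frac1{4\sigma(w)^2}.
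\]
Thus the heat trace determines first $q_P$ and then $\sigma(w)$.
\end{proof}

\subsection{The shortest loops}\label{ss:paths}
We next find open sets of tuples on which the extremal loop is a doubled segment. Label $I=\{0,\dots,d\}$, and for $S\subset I$ put $w_S=\sum_{i\in S}w_i$.

\begin{lemma}\label{lem:branches}
Each of the following identities holds, with $\sigma>0$, on a non-empty open set of tuples with sum zero.
\begin{enumerate}[(a)]
\item $4\sigma(w)^2=|w_S|^2$, for any given $S\subset I$ that contains some but not all of the elements of $I_+$.
\item $4\sigma(w)^2=|w_0|^2-(w_0\cdot w_j)^2/|w_j|^2$, for any given $j\in I_-$, provided that $I_+=\{0,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a closed curve $\gamma$ and $i\in I_+$, let $x_i\in\gamma$ be a point that maximizes $w_i\cdot x$.

(a) We may assume that $0\in S\cap I_+$ and $1\in I_+\setminus S$. Put
\[
v_0=w_0+w_{S\cap I_-},\qquad v_1=w_1+w_{I_-\setminus S},\qquad v_i=w_i\ \text{ for the other }i\in I_+ .
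\]
The $v_i$ have sum zero, and those with $i\in S$ have sum $w_S$. Bounding each minimum in $Y_w$ by the value at $x_0$ or $x_1$ gives $Y_w(\gamma)\le\sum_{i\in I_+}v_i\cdot x_i$. List $I_+$ as $i_1,\dots,i_p$ in the order in which $\gamma$ visits the points $x_i$, put $i_{p+1}=i_1$, and let $s_k=v_{i_1}+\dots+v_{i_k}$. For any $a\in\R^d$, summation by parts gives
\begin{equation}\label{eq:parts}
Y_w(\gamma)\le\sum_{k=1}^p(s_k-a)\cdot(x_{i_k}-x_{i_{k+1}})\le\max_k|s_k-a|\,\length(\gamma).
\end{equation}

Now fix a unit vector $e$ and consider a collinear tuple $w_i=a_ie$. We take $a_0=1$, we take $a_2,\dots,a_d$ small and non-zero, and we let $a_1$ be determined by $\sum a_i=0$. We choose the signs so that
\[
a_i>0\iff i\in S\quad(i\in I_+),\qquad a_j<0\iff j\in S\quad(j\in I_-).
\]
Then $v_i\cdot e>0$ for $i\in S\cap I_+$, and $v_i\cdot e<0$ for $i\in I_+\setminus S$. Each difference $s_k-s_l$ is a sum of the $v_i$ over a cyclic interval. So $|s_k-s_l|\le|w_S|$, with equality only if the interval is $S\cap I_+$ or its complement in $I_+$.

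If equality never occurs, the points $s_k$ lie in an open ball of diameter $|w_S|$. If it occurs for a pair $k,l$, then $s_k-s_l=\pm w_S$ for every tuple, and the other points lie in the open ball with diameter $[s_l,s_k]$. Both situations persist under small perturbations of $w$, and there are only finitely many orders. Hence \eqref{eq:parts} gives $\sigma(w)\le|w_S|/2$ for all nearby tuples.

For nearby tuples, $w_i\cdot w_S$ has the sign of $a_i$. The segment from $0$ to $w_S$, traversed twice, therefore has $Y_w=|w_S|^2$ and length $2|w_S|$. So equality holds.

(b) Put $\tau=-w_0\cdot w_j/|w_j|^2$ and $z=w_0+\tau w_j$. Then $z\perp w_j$, and $|z|^2$ is the right side of (b). Consider the open conditions
\[
0<\tau<1,\qquad z\ne0,\qquad w_k\cdot z>0\quad(k\in I_-\setminus\{j\}).
\]
They hold, for instance, when $w_j=e_2$, $w_0=e_1-\frac12e_2$ and $w_k=e_1$. Bound the minimum of $w_j\cdot x$ by $\tau w_j\cdot x_0+(1-\tau)w_j\cdot x_1$, and bound the other minima by their values at $x_1$. This gives
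\[
Y_w(\gamma)\le z\cdot(x_0-x_1)\le\tfrac12|z|\length(\gamma).
\]
We have $w_0\cdot z=|z|^2$ and $w_1\cdot z<0$. So the segment from $0$ to $z$, traversed twice, has $Y_w=|z|^2$, and equality holds.
\end{proof}

In each case, the interior of the set on which the identity holds and $\sigma>0$ is invariant under $O(d)$ and positive scalings. It can therefore serve as $\cO$ in Proposition~\ref{prop:hear}.

\section{Spectral finiteness for generic polytopes}\label{s:finite}

\subsection{Infinitesimal rigidity}

\begin{defn}
Fix $\beta$. An admissible polytope is \emph{regular} if the differentials at that point of the functions $Z_\beta(t;\cdot)$, $t>0$, span a space of dimension $D$.
\end{defn}

The dimension is never larger than $D$, because the heat trace is invariant under rigid motions. The regular polytopes form an open set that is invariant under isometries and relabeling.

\begin{thm}\label{thm:rank}
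If $\beta\ne0$, then almost every polytope in $\cP_N$ is regular.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:analytic}(a), it suffices to find one regular polytope in each chamber $\cC$.

\smallskip
\emph{The Dirichlet case.} Let $r$ be the largest dimension, over all points of $\cC$, of the span of the differentials $dZ_\infty(t;\cdot)$. Choose $t_1,\dots,t_r$ so that the analytic form
\[
\omega=dZ_\infty(t_1;\cdot)\wedge\dots\wedge dZ_\infty(t_r;\cdot)
\]
is not identically zero, and fix $P_0\in\cC$ with $\omega(P_0)\ne0$. Let $\cA$ be the vector space of analytic functions $g$ on $\cC$ such that $\omega\wedge dg\equiv0$.

We claim that an analytic function $g$ on $\cC$ belongs to $\cA$ if there is a non-empty open set $\cV\subset\cC$ in which isospectral polytopes have the same value of $g$. Indeed, $\cV$ contains a point where $\omega\ne0$. Near that point the functions $Z_\infty(t_i;\cdot)$ define a submersion. By the maximality of $r$, every $Z_\infty(t;\cdot)$ is constant on the local fibers of this submersion. Each local fiber thus consists of isospectral polytopes, and $g$ is constant on it. So $\omega\wedge dg$ vanishes on an open set. Since $\cC$ is connected, it vanishes everywhere.

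Let $I$ be a wall circuit of $P_0$, and write $g_{ij}=w_i\cdot w_j$. By the claim and Proposition~\ref{prop:hear}, the right sides of the identities in Lemma~\ref{lem:branches} belong to $\cA$. Take $S=\{i\}$, $\{i,j\}$ and $\{i,j,k\}$, with $i\in I_+$ and distinct $j,k\in I_-$. This gives
\begin{equation}\label{eq:inA}
g_{ii}\in\cA,\qquad 2g_{ij}+g_{jj}\in\cA,\qquad g_{jk}\in\cA .
\end{equation}
We now show that all the inner products belong to $\cA$.

Suppose first that $p=|I_+|\ge3$. Two-element subsets $S\subset I_+$ give $g_{ii'}\in\cA$ for $i,i'\in I_+$. For $j\in I_-$, the relation $w_I=0$ gives
\[
\sum_{i\in I_+}(2g_{ij}+g_{jj})=(p-2)g_{jj}-2\sum_{k\in I_-\setminus\{j\}}g_{jk}.
\]
By \eqref{eq:inA}, we get $g_{jj}\in\cA$ and then $g_{ij}\in\cA$.

Suppose next that $I_+=\{0,1\}$. For $j\in I_-$ put $x=g_{0j}$ and $y=g_{jj}$. By \eqref{eq:inA} and Lemma~\ref{lem:branches}(b), both $2x+y$ and $x^2/y$ belong to $\cA$. Their Jacobian with respect to $(x,y)$ is $-2x(x+y)/y^2$. It does not vanish identically on $\cC$, since $\cC$ is invariant under $GL^+(d,\R)$. Hence $\omega\wedge dx$ and $\omega\wedge dy$ vanish on a dense set, and $x,y\in\cA$. The inner products that involve $w_1$ are linear combinations of the others, because $w_I=0$.

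Now take a tangent vector at $P_0$ that is annihilated by all $dZ_\infty(t_i;\cdot)$. Since $\omega(P_0)\neq 0$, it is annihilated by $dg$ for every $g\in\cA$. By Lemma~\ref{lem:rigid}, it is an infinitesimal rigid motion. Therefore $r=D$, and $P_0$ is regular.

\smallskip
\emph{The Robin case.} Keep $P_0$ and $t_1,\dots,t_D$, and define $\omega_\alpha$ in the same way as $\omega$, using $Z_\alpha$ in place of $Z_\infty$. By Lemma~\ref{lem:analytic}(b), $\omega_\alpha(P_0)\ne0$ for large $\alpha$. By Lemma~\ref{lem:analytic}(a), the same is then true for all $\alpha$ outside a discrete subset of $\R$. Given $\beta\in\R\setminus\{0\}$, choose such an $\alpha$ with $c=\alpha/\beta>0$. Scaling gives
\[
Z_\beta(c^2t;cP)=Z_\alpha(t;P).
\]
So $cP_0\in\cC$ is regular for $\beta$.
\end{proof}

\subsection{Finiteness}

\begin{thm}\label{thm:finite}
Let $d\ge2$, $N\ge d+1$ and $\beta\in(\R\setminus\{0\})\cup\{\infty\}$. There is an open set $\mathcal U\subset\cP_N$ of full measure with the following property. If $P\in\mathcal U$, then the convex polytopes that have at most $N$ facets and are isospectral to $P$ fall into finitely many congruence classes. Each of them has exactly $N$ facets and is regular.
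\end{thm}

\begin{proof}
Let $\mathcal B$ be the set of convex polytopes with at most $N$ facets that are not regular elements of $\cP_N$. Let $\mathcal U$ be the set of $P\in\cP_N$ that are isospectral to no element of $\mathcal B$.

\smallskip
\emph{The set $\mathcal U$ is open.} Suppose that $P_n\to P$ in $\cP_N$ and that $P_n$ is isospectral to $Q_n\in\mathcal B$. By Weyl's law, $Q_n$ has the same volume as $P_n$. So Proposition~\ref{prop:compact} yields a limit $Q$, which is isospectral to $P$. Since regularity is an open condition, $Q\in\mathcal B$. Hence $P\notin\mathcal U$.

\smallskip
\emph{The set $\mathcal U$ has full measure.} For positive rationals $\mathbf t=(t_1,\dots,t_D)$, put
\[
F_{\mathbf t}(Q)=\big(Z_\beta(t_1;Q),\dots,Z_\beta(t_D;Q)\big)\in\R^D .
\]
We claim that $F_{\mathbf t}(\mathcal B)$ has measure zero. The admissible polytopes in $\mathcal B$ are critical points of $F_{\mathbf t}$, so Sard's theorem applies to them.

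For the others, note that a polytope with $N'$ facets can be labeled and moved so that $\nu_1,\dots,\nu_d$ are independent, with $\nu_i\in\operatorname{span}(e_1,\dots,e_i)$ and $h_i=0$ for $i\le d$. These normalized polytopes form a manifold of dimension $dN'-d(d+1)/2$. Those with $N'<N$, together with the non-admissible ones with $N'=N$, form a semialgebraic set of dimension less than $D$. This set is a finite union of analytic manifolds of dimension less than $D$, on each of which the labeled face lattice is constant. By Lemma~\ref{lem:analytic}, $F_{\mathbf t}$ is analytic on each of them, so their images have measure zero. This proves the claim.

Every regular polytope has a neighborhood on which some $F_{\mathbf t}$ is a submersion. In that neighborhood, the complement of $\mathcal U$ lies in the preimage of $F_{\mathbf t}(\mathcal B)$, which has measure zero. Theorem~\ref{thm:rank} now shows that $\mathcal U$ has full measure.

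\smallskip
\emph{Finiteness.} Let $P\in\mathcal U$. Suppose that $Q_1,Q_2,\dots$ are pairwise non-congruent, have at most $N$ facets, and are isospectral to $P$. By Proposition~\ref{prop:compact}, we may assume that they converge to a polytope $Q$ isospectral to $P$. Then $Q$ is regular, and the convergence holds in $\cP_N$. Choose $\mathbf t$ so that $F_{\mathbf t}$ is a submersion at $Q$. Near $Q$, the fiber of $F_{\mathbf t}$ through $Q$ is a manifold of dimension $d(d+1)/2$. It contains the orbit of $Q$ under rigid motions, which has the same dimension, so the two coincide near $Q$. Thus $Q_n$ is congruent to $Q$ for all large $n$, which is a contradiction.
\end{proof}

In the Dirichlet case, Proposition~\ref{prop:long} lets us replace the whole spectrum by a finite part of it.

\begin{thm}\label{thm:fewer}
Let $\beta=\infty$ and $P\in\mathcal U$. There is an integer $K=K(P)$ such that every convex polytope with at most $N$ facets that has the same first $K$ eigenvalues as $P$ is isospectral to $P$. In particular, there are only finitely many such polytopes up to congruence.
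\end{thm}

\begin{proof}
Otherwise there are polytopes $Q_n$, $n\ge2$, with at most $N$ facets, that share their first $n$ eigenvalues with $P$ but are not isospectral to $P$. By Proposition~\ref{prop:compact}(ii), we may assume that they converge to a polytope $Q$ isospectral to $P$. Again $Q$ is regular, and the convergence holds in $\cP_N$.

For each distinct eigenvalue $\mu$ of $Q$, let $S_\mu$ be the sum of the functions $\lambda_j$ over the indices $j$ with $\lambda_j(Q)=\mu$. By analytic perturbation theory, $S_\mu$ is analytic near $Q$. Along an analytic curve through $Q$, the forms in the proof of Lemma~\ref{lem:analytic} show that the eigenvalue branches satisfy $|\lambda_j'|\le C\lambda_j$. We may therefore differentiate term by term, and we find that at $Q$
\[
dZ_\infty(t;\cdot)=-t\sum_\mu e^{-t\mu}\,dS_\mu .
\]
Since $Q$ is regular, some $D$ of the differentials $dS_\mu$ are independent. As in the previous proof, the common level set of these $D$ functions coincides near $Q$ with the orbit of $Q$. For large $n$, the polytope $Q_n$ lies in this level set. It is then congruent to $Q$, and hence isospectral to $P$, which is a contradiction.
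\end{proof}

\section{Outlook}\label{s:outlook}

For Steklov eigenvalues of polygons, \cite{DGMRV} gives explicit genericity conditions and explicit bounds on the size of isospectral sets. Our results hold in every dimension but are not explicit. The reason is that we hear one length at a time. Analytic continuation transports the infinitesimal information in these lengths across a chamber, but it does not compare two distant polytopes. A description of the later exponential terms in \eqref{eq:expansion}, or of the wave trace of a polytope, might lead to generic uniqueness. It might also remove the restriction on the number of facets of the competing polytopes.

The Neumann problem escapes our method for a specific reason. We reached the Robin problems from the Dirichlet problem by analytic continuation in $\beta$ and scaling, and $\beta=0$ is the only real value that scaling does not move. A Neumann analogue of Proposition~\ref{prop:hear} would give infinitesimal rigidity by the same argument, but we have no substitute for the positivity used in \eqref{eq:expansion}.

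Finally, it is natural to return to the Steklov problem. Hu, Shi and Tang \cite{HST} recently constructed non-congruent strictly convex plane domains with the same Steklov spectrum, so convexity alone does not give uniqueness there. We do not know whether the finiteness theorem of \cite{DGMRV} extends to the Steklov spectrum of convex polytopes in dimension three and higher.

\end{document}
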